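\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bo}[1]{\boldsymbol{#1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title{Counting linear relations in families of powers of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11G50, 14K05, 30F45}

\begin{document}

\begin{abstract}
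Barroero and Capuano proved that $n$ independent sections of the Legendre family over a curve $\cC/\Qbar$ satisfy two independent relations at only finitely many points of $\cC$. We show that the number of such points is $O_{n,\epsilon}((g+m)K^\epsilon)$. Here $g$ is the genus of $\cC$, $m$ is its degree over the $\lambda$-line, and $K$ is the product of its degree, its logarithmic height and the degree of its field of definition. In particular the bound is essentially quadratic in the degree. It is optimal up to the factor $K^\epsilon$, and it also covers the relations on CM fibers.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $n\geq2$ and write $E_\lambda$ for the Legendre curve
$$
Y^2=X(X-1)(X-\lambda).
$$
Let $\cC\subseteq\mathbb A^{2n+1}$ be a geometrically irreducible curve over a number field $k\subseteq\C$, with coordinates $(x_1,y_1,\dots,x_n,y_n,\lambda)$. We assume throughout that $\lambda$ is non-constant and that the $P_j=(x_j,y_j)$ are points of $E_\lambda$, linearly independent over $\Z$. We call a point $\bo c\in\cC(\C)$ with $\lambda(\bo c)\neq0,1$ \emph{exceptional} if
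\begin{enumerate}[(i)]
\item $P_1(\bo c),\dots,P_n(\bo c)$ satisfy two independent relations over $\Z$, or
\item $E_{\lambda(\bo c)}$ has complex multiplication and $P_1(\bo c),\dots,P_n(\bo c)$ are linearly dependent over its endomorphism ring.
\end{enumerate}

The main theorem of Barroero and Capuano \cite{BC} says that only finitely many points satisfy (i). The case $n=2$ is due to Masser and Zannier \cite{MZ10,MZ12}, and Barroero \cite{Bar} proved finiteness for (ii). Later, Barroero and Dill \cite{BD} allowed curves over $\C$, and DeMarco and Mavraki \cite{DM} allowed relations that hold up to a point of small height.

In this article we ask how many exceptional points there can be. Let $d$ be the degree of $\cC$, let $g$ be its geometric genus, and let $m$ be the degree of the function $\lambda$. Then $g+m\leq d^2$. Let $f_j$ be an irreducible polynomial over $k$ with $f_j(x_j,\lambda)=0$, and let $h$ be the largest of the absolute logarithmic projective heights of $f_1,\dots,f_n$. We put
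$$
K=d\,(1+h)\,[k:\Q].
$$

\begin{theorem}\label{main}
For every $\epsilon>0$ there is a constant $c(n,\epsilon)$ such that every curve $\cC$ as above has at most
$$
c(n,\epsilon)\,(g+m)\,K^\epsilon
$$
exceptional points. In particular, it has at most $c(n,\epsilon)\,d^{2+\epsilon}\big((1+h)[k:\Q]\big)^\epsilon$ of them.
\end{theorem}

The exponents $1$ of $g+m$ and $2$ of $d$ cannot be lowered, for any $n$.

\begin{theorem}\label{lower}
For every $n\geq2$ there are $\gamma>0$ and curves $\cC$ as above, of arbitrarily large degree $d$ and with $K\leq d^\gamma$, on which at least $d^2/\gamma$ points satisfy \textup{(i)}.
\end{theorem}

Let us compare this with earlier work. An effective form of the Zilber--Pink conjecture for all mixed Shimura varieties has very recently been announced by Alp\"oge and a collaborator, and a proof has been released by OpenAI \cite{OAI}. We know these works only through the account in \cite{DO}, and we do not use them. By applying the conjecture to fibered powers of the family of all curves of degree $d$, one expects a bound depending only on $n$ and $d$. However, the ambient dimension then grows with $d$, and we know of no estimate for the growth of such a bound.

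For $n=2$, Binyamini \cite{Bin} obtained bounds that are polynomial in the degree, the height and the degree of the field. The counting theorems of Binyamini, Jones, Schmidt and Thomas \cite{BJST} and of Binyamini, Novikov and Zak \cite{BNZ} are suited to arbitrary $n$. The latter is polylogarithmic in the height, but in both the degree appears to an unspecified power depending on the dimension.

Quadratic bounds are known for torsion points on curves in constant groups, by Beukers and Smyth \cite{BS} for tori and by Galateau and Mart\'inez \cite{GM} for a fixed abelian variety. For curves of bounded genus in abelian varieties see also \cite{Sing}. The quadratic bounds rest on Galois automorphisms that act on all torsion points by an algebraic rule, and this tool is not available here. To our knowledge, Theorem \ref{main} is new already for $n=2$.

The statement one would most like to have is the bound $c(n)(g+m)$, with no factor $K^\epsilon$. We can neither prove nor disprove it.

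Like \cite{BC}, we follow the strategy of Pila and Zannier \cite{PZ}. At an exceptional point, the vector $Z$ of periods and elliptic logarithms lies on a linear variety of codimension $2$ and small height. After removing some points, $\cC$ becomes a hyperbolic surface of area about $g+m$, and we count on each of its discs separately. In Section \ref{sec:count}, a version of the determinant method of Bombieri and Pila \cite{BP} shows that a disc contains few exceptional points, provided that integer forms in $Z$ of small height have few zeros there.

This proviso is the main difficulty. A form may have very many zeros in one disc, and the form may change from one disc to the next. We show in Section \ref{sec:zeros} that the discs can be subdivided, at a logarithmic cost in their number, so that the proviso holds for all these forms at once. The reason is that a form with many zeros is very small on a large region, while Liouville's inequality prevents such regions from overlapping. Section \ref{sec:periods} contains the analytic estimates needed for this, and Section \ref{sec:height} contains the arithmetic input.

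The letter $\gamma$ denotes a positive constant depending only on $n$, possibly different at each occurrence. The dependence of the constants implied by $\ll$ and $O(\cdot)$ is specified in each section.

\section{The Zilber--Pink conjecture and a lower bound}

The $n$-th fibered power of the Legendre family has dimension $n+1$. A special subvariety of codimension at least $2$ lies either in the kernel of two independent integer relations or in a proper algebraic subgroup of a CM fiber; see \cite{Bar}. So the exceptional points are exactly those whose finiteness is predicted by the Zilber--Pink conjecture. We first show that they can be numerous. Implied constants in this section depend only on $n$.

\begin{proof}[Proof of Theorem \ref{lower}]
Let $\ell\geq5$ be prime and let $\psi_\ell\in\Z[X,\lambda]$ be the $\ell$-th division polynomial. It has degree $(\ell^2-1)/2$ and leading coefficient $\ell$ in $X$, total degree $O(\ell^2)$, and logarithmic height $\ell^{O(1)}$. Put
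$$
f(X,\lambda)=\psi_\ell(X,\lambda)-3\psi_\ell(2,\lambda).
$$
The reduction of $\psi_\ell$ modulo $3$ is irreducible over $\overline{\mathbb F}_3(\lambda)$, because the Galois group of the abscissas of the $\ell$-torsion points is $\mathrm{PSL}_2(\mathbb F_\ell)$ \cite{Igusa}. By Gauss's lemma, $f$ is irreducible over $\Qbar$.

Let $\cC$ be a component of the curve given by $f(x_1,\lambda)=0$, by $x_j=3j-4$ for $2\leq j\leq n$, and by $P_j\in E_\lambda$ for all $j$. For $j\geq2$ the polynomial $f(X,3j-4)$ is separable and coprime to $X(X-1)(X-3j+4)$, as one sees modulo $3$. Hence inertia at $\lambda=3j-4$ sends $P_j$ to $-P_j$ and fixes the other $P_i$. It follows that there are at most two components, so we may take $[k:\Q]\leq2$. Also $\ell^2\ll d\ll\ell^2$, and $K\leq d^\gamma$.

Inertia at a smooth fiber fixes all torsion points. So $P_2,\dots,P_n$ have infinite order, and an identical relation could only involve $P_1$. The real coordinates of $P_2$ with respect to the periods define a local diffeomorphism on some open set, by \eqref{betti} below. Hence $P_2$ has order $\ell$ for $\gg\ell^2$ values $\lambda_0\neq0,1$, once $\ell$ is large.

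For each such value we have $f(X,\lambda_0)=\psi_\ell(X,\lambda_0)$. This gives at least $(\ell^2-1)/2$ points of $\cC$ above $\lambda_0$ where $\ell P_1=\ell P_2=O$. Finally, if $P_1$ were identically torsion, it would have order $\ell$, and $\psi_\ell(2,\lambda)$ would vanish identically. Thus the $P_j$ are independent, and $\gg\ell^4$ points satisfy (i).
\end{proof}

\section{Points lying on linear varieties of small height}\label{sec:count}

Let $V$ be the $\Q$-vector space of forms of degree $\kappa$ in $n+2$ variables. Let $r=\dim V$, and let $\|\cdot\|$ be the Euclidean norm of the coefficients. The \emph{height} $H(F)$ of a non-zero subspace $F\subseteq V$ is the covolume of its lattice of integer forms. We use the following consequences of Minkowski's theorem and Cramer's rule, for $T\geq2$ and with constants depending on $r$.

A subspace of height at most $T$ has a basis of integer forms of norm $T^{O(1)}$, and the span of integer forms of norm at most $T$ has height $T^{O(1)}$. If $F$ and $F'$ have height at most $T$, then every $P\in(F+F')_\C$ is the sum of an element of $F_\C$ and an element of $F'_\C$, both of norm at most $T^{O(1)}\|P\|$.

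The \emph{mass} of a subharmonic function $v$ is the measure $\Delta v$. Pairing with a bump function shows the following. If two subharmonic functions differ by $O(L)$ on a disc, then the mass of one on a proportionally smaller concentric disc exceeds the mass of the other on the whole disc by at most $O(L)$.

\begin{proposition}\label{local}
Given $a\geq1$ and $\epsilon>0$, there are $\kappa$ and $A$, depending only on $n,a,\epsilon$, with the following property. Let $L$ be large. Let $Z$ be a holomorphic map from the unit disc to $\C^{n+2}$ whose first coordinate has no zero and on which no non-zero form vanishes identically. Suppose that, for each non-zero $F\subseteq V$ with $H(F)\leq e^{AL}$, the function
$$
\log\max\{|P(Z)|:P\in F_\C,\ \|P\|=1\}
$$
has mass at most $BL$ on $|\zeta|<7/8$. Let $\mathcal T$ be the set of $\zeta$ with $|\zeta|<1/4$ such that
$$
\bo a\cdot Z(\zeta)=\bo b\cdot Z(\zeta)=0
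$$
for some linearly independent vectors $\bo a,\bo b$ whose entries are integers of an imaginary quadratic field, of modulus at most $e^{aL}$. The field may depend on $\zeta$. Then $|\mathcal T|\ll e^{\epsilon L}$.
\end{proposition}

Implied constants in this section depend on $n,a,\epsilon,B$. We prove two lemmas first.

Let $q\geq 2$ be an integer, and let $M\subseteq(\C^{n+2})^{\otimes2q}$ be the span of the tensors $(\bo a\wedge\bo b)^{\otimes q}$. This is the irreducible representation of $\mathrm{GL}_{n+2}$ of highest weight $(q,q)$, and $\dim M\leq q^\gamma$. For $Z\in\C^{n+2}$, let $\iota_Z$ be the linear map on $M$ that lists the $2q$ contractions with $Z$. Put $\theta=2(n+1)^2/q^2$.

\begin{lemma}\label{schur}
For every subspace $N\subseteq M\otimes M$ and generic $Z$, we have
$$
\dim\big(N\cap\ker(\iota_Z\otimes\iota_Z)\big)\leq\theta\dim N .
$$
\end{lemma}

\begin{proof}
For $Z\neq0$, the kernel $M_Z$ of $\iota_Z$ is the span of the $(\bo a\wedge\bo b)^{\otimes q}$ with $\bo a\cdot Z=\bo b\cdot Z=0$. To see this, apply in each tensor factor a projection onto the hyperplane annihilating $Z$. The hook-content formula gives
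$$
\frac{\dim M_Z}{\dim M}=\frac{n(n+1)}{(n+q)(n+q+1)}\leq\frac\theta2 .
$$
By Schur's lemma, the orthogonal projector $\pi_Z$ onto $M_Z$ averages over unit vectors $Z$ to this ratio times the identity.

The kernel of $\iota_Z\otimes\iota_Z$ is $M_Z\otimes M+M\otimes M_Z$, and its projector is at most $\pi_Z\otimes1+1\otimes\pi_Z$. So the dimension in question is at most the trace of the compression of $\pi_Z\otimes1+1\otimes\pi_Z$ to $N$. This trace has average at most $\theta\dim N$. The bound therefore holds for some $Z$, and hence for generic $Z$.
\end{proof}

\begin{lemma}\label{cover}
Let $p=(p_0,\dots,p_l)\not\equiv0$ be holomorphic near $|\zeta|\leq3/4$, with $l\ll1$. Suppose that $\log\|p\|$ has mass $\ll L$ on $|\zeta|<3/4$, and let $E$ be the induced map to $\PP^l$. Let $0<\eta<1/2$ and $L\leq\Lambda\ll L$. Apart from $O(L)$ points, which include the zeros of $p$, the disc $|\zeta|<1/4$ is covered by $O(L^5\eta^{-2})$ sets of the following two kinds:
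\begin{enumerate}[(a)]
\item a disc of radius $\eta s$, such that $E$ varies by less than a prescribed small constant on the concentric disc of radius $s$;
\item a set on which $E$ varies by $O(e^{-\Lambda})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Riesz decomposition, we may divide $p$ by a holomorphic function without zeros so that $\|p\|\leq1$ on $|\zeta|<3/4$ and $\|p(\zeta_0)\|\geq e^{-O(L)}$ for some $|\zeta_0|<1/8$. After a unitary change of coordinates, all the $|p_i(\zeta_0)|$ are equal. By Jensen's formula, $p_i$ has $O(L)$ zeros in $|\zeta|<5/8$. By the Borel--Carath\'eodory inequality, its quotient by the monic polynomial with these zeros has logarithmic derivative $O(L)$ on $|\zeta|<1/2$. Let $\Xi$ consist of $0$ and all these zeros.

Fix $\xi\in\Xi$. Consider the points $\zeta\neq\xi$ with $|\zeta|<1/4$ for which $\xi$ is a nearest point of $\Xi$, and put $t=|\zeta-\xi|$. We have $p_i'/p_i\ll L/t$ within distance $t/2$ of $\zeta$. So the points with $t$ in a given dyadic range are covered by $O(L^2\eta^{-2})$ discs of kind (a).

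We cover in this way all $t$ that are within a factor $e^{2\Lambda}$ of $1$ or of some $|\xi-\xi'|$ with $\xi'\in\Xi$. The other $t$ form $O(L)$ intervals. On each of them,
$$
p_i(\zeta)=c_i(\zeta-\xi)^{e_i}\big(1+O(Le^{-2\Lambda})\big)
$$
for some $c_i\in\C^*$ and $e_i\in\Z$. We also cover by discs those $t$ for which two of the $|c_i|t^{e_i}$ with different exponents are within a factor $e^{2\Lambda}$ of each other. In all we have used $O(L^2)$ dyadic ranges. Each of the $O(L)$ remaining intervals gives a set of kind (b). Summing over $\xi$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Take $q$ large, so that in particular $\theta\leq1/8$, and put $\kappa=2(\dim M)^2$. For $\zeta\in\mathcal T$, choose $\bo a,\bo b$ as in the statement and set
$$
v=(\bo a\wedge\bo b)^{\otimes q},\qquad w_\zeta=v\otimes\bar v+\bar v\otimes v .
$$
Then $w_\zeta$ is a non-zero tensor with coordinates in $\Z$ and norm at most $e^{5qaL}$. It is killed by $\iota_{Z(\zeta)}\otimes\iota_{Z(\zeta)}$. The \emph{rank} of a subset of $\mathcal T$ is the dimension of the span of its $w_\zeta$. Put $\eta=e^{-48\theta qaL}$ and $\Lambda=12qaL$.

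We claim that a subset of rank $s\geq1$ is the union of $O(L)$ points and $O(L^5\eta^{-2})$ subsets of rank at most $s/2$.

Let $N$ be the span, and choose a basis among the $w_\zeta$. The restriction of $\iota_Z\otimes\iota_Z$ to $N$ is given by a matrix of quadratic forms in $Z$ with integer coefficients of size $e^{O(L)}$. By Lemma \ref{schur}, its generic rank is $s-\rho$ with $\rho\leq\theta s$. Choose $s-\rho$ generically independent rows. Their maximal minors, multiplied by a power of the first variable, span a non-zero subspace of $V$ of height at most $e^{AL}$. This determines $A$.

By hypothesis, the minors have $O(L)$ common zeros in $|\zeta|<1/4$. If $\rho=0$, these zeros contain the whole subset and the claim holds. Otherwise, the minors are the Pl\"ucker coordinates of a holomorphic family $E(\zeta)$ of $\rho$-dimensional subspaces of $N$, and $w_\zeta\in E(\zeta)$ away from the common zeros. Passing to an orthonormal basis of $N$ changes the logarithm of the norm of the Pl\"ucker vector by $O(L)$. So Lemma \ref{cover} applies to $E$.

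Put $s'=\lfloor s/2\rfloor+1$, so that $s'\geq\rho/(2\theta)\geq4\rho$. Take $s'$ points of our subset in one of the covering sets, and let $w$ be the exterior product of their tensors $w_\zeta$. On a set of kind (b),
$$
\|w\|\ll e^{5qaLs'}e^{-\Lambda(s'-\rho)}\leq e^{-qaLs'} .
$$
On a disc of kind (a), write the $w_\zeta$ in a holomorphic frame of $E$ that is nearly orthonormal on the larger disc, and expand the frame in its Taylor series. Each order of the expansion supplies only $\rho$ vectors. Hence we gain a factor $\eta$ to the power
$$
\sum_{i=0}^{s'-1}\lfloor i/\rho\rfloor\geq\frac{s'^2}{4\rho}\geq\frac{s'}{8\theta},
$$
and again $\|w\|\ll e^{-qaLs'}$. As $w$ has integer coordinates, it vanishes for $L$ large. This proves the claim.

After at most $\gamma\log q$ applications of the claim, the rank is zero. Therefore
$$
|\mathcal T|\ll L^{O(1)}\exp\big(\gamma aL(\log q)/q\big),
$$
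and it remains to choose $q$ large in terms of $n,a,\epsilon$.
\end{proof}

\section{Periods and elliptic logarithms}\label{sec:periods}

In this section and the next we fix $\kappa\geq1$, and implied constants may depend on $n$ and $\kappa$. We also fix $L\geq\log K$, sufficiently large in terms of $n$ and $\kappa$. It is important that the exponents $\gamma$ do \emph{not} depend on $\kappa$; constant factors that do are absorbed in $e^L$.

Let $\mathcal B$ be the smooth projective model of $\cC$. The $P_j$ extend to sections wherever $\lambda\neq0,1,\infty$. There we consider the multivalued vector
$$
Z=(\omega_1,\omega_2,z_1,\dots,z_n)^t .
$$
Here $\omega_1,\omega_2$ are a basis of the periods of $dX/2Y$, with $\tau=\omega_2/\omega_1$ in the upper half-plane, and $z_j$ is a logarithm of $P_j$. The $z_j$ are algebraically independent over $\C(\omega_1,\omega_2)$, by a theorem of Bertrand \cite{Ber}; see \cite[Lemma 5.1]{BC}. As $\tau$ is not constant, no non-zero form vanishes identically on $Z$.

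Monodromy acts on $Z$ through $G(\Z)$, where $G$ is the group of matrices
$$
(\mathsf A,u)=\begin{pmatrix}\mathsf A&0\\u&1_n\end{pmatrix},\qquad\mathsf A\in\SL_2,\quad u\in\mathrm{Mat}_{n\times2}.
$$
Write $z_j=\beta_{j1}\omega_1+\beta_{j2}\omega_2$ with real coefficients. By \cite[Theorem 3.2]{CDMZ}, the integral of $d\beta_{j1}\wedge d\beta_{j2}$ is, up to normalization, the canonical height of $P_j$ over the function field. Hence
\begin{equation}\label{betti}
0<\int_{\mathcal B}d\beta_{j1}\wedge d\beta_{j2}\ll d .
\end{equation}

Let $W$ be the Wronskian, with respect to $\lambda$, of the $r$ monomials of degree $\kappa$ in $Z$.

\begin{lemma}\label{wronski}
The function $W$ is a non-zero rational function on $\mathcal B$ of degree $\ll g+m$. There is a set $\cZ\subseteq\PP^1(\Qbar)$ of at most $e^{\gamma L}$ points, of degree and logarithmic height at most $e^{\gamma L}$, which contains $0,1,\infty$, the branch points of $\lambda$, and the images of the zeros of $W$. If $\lambda(t)\notin\cZ$ is rational of logarithmic height at most $e^L$, then $\big|\log|W(t)|\big|\leq e^{\gamma L}$.
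\end{lemma}

\begin{proof}
The monomials are linearly independent, so $W\neq0$. The Picard--Fuchs operator
$$
4\lambda(1-\lambda)\partial_\lambda^2+4(1-2\lambda)\partial_\lambda-1
$$
kills $\omega_1$ and $\omega_2$. It sends $z_j$ to a fixed rational expression over $\Q$ in $\lambda,x_j,y_j,x_j',x_j''$. Applying an element of $G(\C)$ to $Z$ changes neither these differential equations nor $W$. At any given general point we can thus arrange that $z_j=z_j'=\omega_1'=\omega_2=0$ and $\omega_1=1$. Then $\omega_2'$ equals $\omega_1\omega_2'-\omega_2\omega_1'$, which is an absolute constant divided by $\lambda(1-\lambda)$. Rescaling $\omega_2$ only multiplies $W$ by a constant.

Now compute the derivatives of $x_j$ from $f_j(x_j,\lambda)=0$. We find that, up to a constant factor depending only on $n$ and $\kappa$, $W$ is a quotient of two polynomials in the coordinates, over $k$, of degree $\ll d$ and height $\ll K^2$.

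Take the characteristic polynomial of each of these two on the fibered product of the $n$ curves $\{f_j=0,\ P_j\in E_\lambda\}$ over the $\lambda$-line, and then its norm to $\Q$. So each satisfies an equation over $\Z[\lambda]$ of degree and height $\ll K^\gamma$, whose extreme coefficients we may assume non-zero. We include the roots of these coefficients in $\cZ$. The branch points other than $0,1,\infty$ are roots of the leading coefficient or the discriminant of some $f_j$, or of $f_j(0,\lambda)f_j(1,\lambda)f_j(\lambda,\lambda)$, and we include these too. The bound for $W(t)$ follows from the two equations.

It remains to count the poles of $W$. At a point with ramification index $e$ and $\lambda\neq0,1,\infty$, the order of the pole is $\ll e-1$. Above $0,1,\infty$, the Tate parametrization shows that $Z$ grows at most logarithmically in sectors. So the order of the pole there is $\ll e$, by Cauchy's estimates. The Riemann--Hurwitz formula gives a total $\ll g+m$.
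\end{proof}

Let $\Pi\subseteq\mathcal B$ consist of the points above $0,1,\infty$, the ramification points of $\lambda$, and the zeros of $W$. Then $|\Pi|\ll g+m$. Give $\Sigma=\mathcal B(\C)\setminus\Pi$ its complete hyperbolic metric, whose area element we denote by $d\mathcal A$. The total area is $\ll g+m$. We refer to \cite{Buser} for the standard facts on hyperbolic surfaces used below.

The points of $\Pi$ have disjoint cusp neighborhoods isometric to $\{\im w>1\}/\Z$. Put $I=\im w$ on these neighborhoods and $I=1$ elsewhere. Fix a constant $\gamma_0$ depending only on $n$; it will be specified in Section \ref{sec:proof}. We call $t\in\Sigma$ \emph{small} if $\lambda(t)$ is algebraic, of degree and logarithmic height at most $e^{\gamma_0L}$. We assume $\gamma_0\geq1$.

\begin{lemma}\label{thin}
Every closed geodesic of $\Sigma$ has length at least $e^{-\gamma L}$, and $I(t)\leq e^{\gamma L}$ for every small point $t$.
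\end{lemma}

\begin{proof}
Let $t$ be small and put $\cZ'=\cZ\cup\{\lambda(t)\}$. By Liouville's inequality, distinct points of $\cZ'$ have chordal distance at least $\exp(-e^{\gamma L})$. A short simple geodesic of length $\ell$ in $\PP^1\setminus\cZ'$ has a collar of modulus $\gg1/\ell$ separating two points of $\cZ'$ from two others. This forces a cross-ratio to be exponentially large in $1/\ell$. So all closed geodesics of $\PP^1\setminus\cZ'$ have length at least $e^{-\gamma L}$. The same holds on the unramified cover $\Sigma'=\mathcal B\setminus\lambda^{-1}(\cZ')$. Hence an annulus in $\Sigma'$ whose core is neither contractible nor peripheral has modulus at most $e^{\gamma L}$.

Consider either the collar of a short geodesic of $\Sigma$ or, if $t$ lies in a cusp, the annulus $1<I<I(t)$. Its core bounds no disc in $\mathcal B$ with fewer than two points of $\Pi\cup\{t\}$. Cut it along the circles through the at most $m|\cZ'|$ points of $\lambda^{-1}(\cZ')$, and apply the preceding bound to each piece. The total modulus is at most $e^{\gamma L}$, which gives both assertions.
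\end{proof}

Let $\D$ be the universal cover of $\Sigma$, with deck group $\Gamma$. By the lemma, a disc of radius $3$ around $x\in\D$ maps to $\Sigma$ with multiplicity at most $e^{\gamma L}I(x)$.

Choose a rational number in $[1/3,2/3]$ of denominator $\ll|\cZ|$ and at distance $\gg1/|\cZ|$ from $\cZ$. Let $t_1$ be a point above it. This point is small.

\begin{lemma}\label{osc}
Let $f$ be a smooth function on $\Sigma$ with $\Delta f\ll1$ and $|f(t_1)|\leq e^{\gamma L}$. Suppose that $(f-a_pI)/\log I$ remains bounded as one approaches each $p\in\Pi$, where $\sum_p|a_p|\ll g+m$. Then
$$
|f|\leq|a_p|I+e^{\gamma L}I^{1/2}
$$
in the cusp at $p$, and $|f|\leq e^{\gamma L}$ outside the cusps.
\end{lemma}

\begin{proof}
In each cusp, subtract from $f$ the function $a_pI$, cut off smoothly between $I=1$ and $I=2$. The result $\tilde f$ lies in $L^2(\Sigma)$ and satisfies $\Delta\tilde f\ll g+m$.

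A simple closed curve either bounds a disc or cusp of area at most its length, or has length at least $e^{-\gamma L}$. So the Cheeger constant of $\Sigma$, and with it the spectral gap, is at least $e^{-\gamma L}$. Hence $\|\tilde f-c\|_2\leq e^{\gamma L}$ for some constant $c$. The mean value inequality on a unit disc of $\D$ now gives $|\tilde f-c|\leq e^{\gamma L}I^{1/2}$. Evaluating at $t_1$ bounds $c$.
\end{proof}

We regard $Z$ as a map on $\D$ and put $\alpha=(\im\bar\omega_1\omega_2)^{1/2}$. Let $\Phi(x)\in G(\R)$ be the matrix whose first two columns are the real and imaginary parts of $Z(x)/\alpha(x)$. If $\sigma\in\Gamma$ has monodromy $M_\sigma$, then $\Phi(\sigma x)=M_\sigma\Phi(x)$.

For $P\in V_\C$ put $\|P\|_x=\|P\circ\Phi(x)\|$, and let $H_x(F)$ be the height for this norm. Define
$$
v_{F,x}(y)=\log\max\{|P(Z(y))|:P\in F_\C,\ \|P\|_x=1\}.
$$
This is subharmonic in $y$; let $\mu_{F,x}$ be its mass. All these objects are equivariant for the action $\sigma P=P\circ M_\sigma^{-1}$. Finally, let $\omega_x(y)$ be the first coordinate of $\Phi(x)^{-1}Z(y)$. It is holomorphic in $y$ and has no zero.

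For a number $Y\geq 1$, write $\Sigma_s=\{I\leq Ye^s\}$, and let $X_s$ be its preimage in $\D$.

\begin{proposition}\label{est}
There are $Y\leq e^{\gamma L}$, a radius $\varrho_*\geq e^{-O(L)}$ and a function $\cD\geq L$ on $\Sigma$ such that all small points lie in $\Sigma_0$ and the following hold for $x\in X_{4r}$.
\begin{enumerate}[(a)]
\item If $\dist(x,y)\leq2$, then $\Phi(x)^{-1}\Phi(y)=(\mathsf A,u)$ with $\mathsf A\ll1$ and $|u|\leq e^{\gamma L}$.
\item There is $M\in G(\Z)$ such that $M\Phi(x)$ has entries at most $e^{\gamma L}$.
\item If $\|P\|_x=1$, then $\log|P(Z)/\omega_x^\kappa|$ is at most $O(L)$ within distance $2$ of $x$, and at least $-O(\cD(x))$ somewhere within distance $\varrho_*$ of $x$. Moreover,
$$
\cD(x)\leq e^{\gamma L},\qquad\int_{\Sigma_{4r}\setminus\Sigma_0}\cD\,d\mathcal A\ll g+m .
$$
\item For every $F\neq0$, the measure $\mu_{F,x}$ of the disc of radius $\varrho_*$ around $x$ is $\ll1$.
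\end{enumerate}
\end{proposition}

\begin{proof}
Let $\zeta$ be a unit disc coordinate on $\D$ centered at $x$. Consider the functions $P(Z)/\omega_x^\kappa$, with $P$ running over an orthonormal basis for $\|\cdot\|_x$. Since $G$ acts on $V$ with determinant $1$, their Wronskian with respect to $\zeta$ has modulus at $x$ equal to
$$
e^{-f(x)}:=|W|\,|d\lambda/d\zeta|^{r(r-1)/2}\,\alpha^{-\kappa r}.
$$
The function $f$ descends to $\Sigma$. Its Laplacian is bounded, because the metric has constant curvature and $\tau$ decreases distances. In a cusp it behaves as in Lemma \ref{osc}, with $a_p\ll|\mathrm{ord}_pW|+e_p$, where $e_p$ is the ramification index. At $t_1$, the Schwarz lemma gives $1/|\cZ|\ll|d\lambda/d\zeta|\ll1$. By Lemma \ref{wronski}, the hypotheses of Lemma \ref{osc} hold.

Put $\cD=|f|+L$ and take $Y=e^{\gamma L}$ with $\gamma$ large. Then small points lie in $\Sigma_0$, and $\cD\ll(|a_p|+1)Y$ on the part of $\Sigma_{4r}\setminus\Sigma_0$ near $p$. That part has area at most $1/Y$. This proves both bounds on $\cD$.

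(a) The bound on $\mathsf A$ is the Schwarz lemma for $\tau$. Replace $Z$ by $\Phi(x)^{-1}Z$, so that $\beta_j(x)=0$ and $\tau$ stays in a fixed compact set on the disc of radius $3$. The form $d\beta_{j1}+\tau\,d\beta_{j2}$ is of type $(1,0)$, so $|\nabla\beta_j|^2d\mathcal A\ll d\beta_{j1}\wedge d\beta_{j2}$ on this disc. By \eqref{betti}, the multiplicity bound and Poincar\'e's inequality, $\beta_j$ is within $e^{\gamma L}$ of a constant $(c_1,c_2)$ in $L^2$. The function $z_j/\omega_1-c_1-c_2\tau$ is holomorphic, so the same holds pointwise on the disc of radius $2$. This bounds $u$.

(b) Lemma \ref{osc} applies to $\log|\lambda|$ and $\log|1-\lambda|$. Hence the $\SL_2(\Z)$-reduced representative of $\tau(x)$ has imaginary part at most $e^{\gamma L}$. It remains to reduce the $z_j$ modulo the periods.

(c) The upper bound follows from (a). Complete $P$ to an orthonormal basis. The value of the Wronskian shows that some derivative of $P(Z)/\omega_x^\kappa$ of order less than $r$ has modulus at least $e^{-O(\cD(x))}$ at $x$. Cauchy's estimates give the lower bound, for any choice of $\varrho_*\geq e^{-O(L)}$.

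(d) We argue as in the theory of disconjugate equations; compare \cite{Kim}. Put $\Lambda=\cD(x)$. By Cramer's rule, the space of functions $P(Z)/\omega_x^\kappa$ has a basis $\zeta^{i-1}+O(\zeta^r)$, $1\leq i\leq r$, bounded by $e^{O(\Lambda)}$ on $|\zeta|\leq3/4$. Let $W_i$ be the Wronskian of the first $i$ of these functions, with $W_0=1$. Then $|W_i(0)|\geq1$, so $W_i$ has $O(\Lambda)$ zeros in $|\zeta|<2/3$.

Choose a circle of radius between $1/4$ and $1/2$ at distance $\gg1/\Lambda$ from all these zeros. By the Poisson--Jensen formula, $W_i'/W_i$ and its first $r$ derivatives are at most $\Lambda^{O(1)}$ on this circle. The monic operator of order $r$ that kills our space is the composite of the operators $\partial_\zeta-W_i'/W_i+W_{i-1}'/W_{i-1}$. So its coefficients are at most $\Lambda^{O(1)}$ on the circle. They are holomorphic because $W_r$ has no zero on $\D$, so the same bound holds inside.

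On a disc of radius $\Lambda^{-O(1)}$, every solution therefore differs from its Taylor polynomial of degree $r-1$ by at most half the maximum of that polynomial. By Jensen's formula, a non-zero solution has $O(1)$ zeros on the disc of half that radius. Up to a constant, $v_{F,x}$ is the average of $\log|P(Z)|$ over the unit sphere of $F_\C$, and (d) follows.
\end{proof}

We may assume $\varrho_*\leq1/100$. We call $MZ$, with $M$ as in (b), \emph{reduced coordinates} at $x$. In these coordinates, $\|\cdot\|_x$ and $\|\cdot\|$ agree up to a factor $e^{O(L)}$, so the facts on heights from Section \ref{sec:count} apply to $H_x$. By (a), for $\dist(x,x')\leq2$ we have
\begin{equation}\label{move}
\log H_{x'}(F)=\log H_x(F)+O(L),\qquad v_{F,x'}=v_{F,x}+O(L).
\end{equation}

\section{Zeros of integer forms in periods and logarithms}\label{sec:zeros}

A \emph{scale} is a function $\varrho:\Sigma\to[\varrho_*,1/100]$ with Lipschitz constant $1/100$. Given a scale, let $sD(x)$ be the disc in $\D$ with center $x$ and radius $s\varrho(x)$, and put $d\nu=\varrho^{-2}d\mathcal A$. One should think of $\nu$ as counting the discs $D(x)$.

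\begin{proposition}\label{key}
For every $A\geq1$ there is a scale with $\nu(\Sigma_1)\ll_A(g+m)L^r$ such that $\mu_{F,x}(D(x))\ll_AL$ whenever $x\in X_1$, $F\neq0$ and $H_x(F)\leq e^{AL}$.
\end{proposition}

The proof applies Green's formula to the region where $v_{F,x}$ is unusually small. We control this region only while the height of $F$ stays moderate, and monodromy can make the height grow exponentially. The next lemma shows that, seen from a point of small height, the part of large height is negligible. The use of the expansion of $\SL_2$ along a random walk is in the spirit of Eskin and Margulis \cite{EM}. We write $\Gamma_F$ for the stabilizer of $F$ in $\Gamma$.

\begin{lemma}\label{walk}
Given $a,c\geq1$, there is $A'=A'(n,\kappa,a,c)$ with the following property. Let $F\neq0$, and let $U\subseteq X_{4r-1}$ be a $\Gamma_F$-invariant set with $\dist(U,\sigma U)\geq\varrho_*/10$ for all $\sigma\notin\Gamma_F$. Let $\Omega$ be the $1/2$-neighborhood of $U$, and let $y_0\in\Omega$ satisfy $H_{y_0}(F)\leq e^{aL}$. Then, with probability at least $1-e^{-cL}$, Brownian motion from $y_0$ does not reach a point $y$ with $H_y(F)\geq e^{A'L}$ before leaving $\Omega$.
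\end{lemma}

\begin{proof}
Cover $\Sigma_{4r}$ by $e^{O(L)}$ open discs of radius $\varrho_*/20$. The lifts of one such disc that meet $U$ form at most one $\Gamma_F$-orbit. Hence $\Omega$ is covered by unit discs whose \emph{centers} lie in $U$ and form $e^{O(L)}$ orbits under $\Gamma_F$.

Let $R$ be a large multiple of $cL$, and let $a'$ be large in terms of $a$ and $R/L$. We follow the path until it first reaches a point $y_1\in\Omega$ with $H_{y_1}(F)=e^{a'L}$, and restart it there. Put $\Phi_1=\Phi(y_1)$ and $\tau_1=\tau(y_1)$.

Suppose that the path goes from $y_1$ to $y$ inside $\Omega$, with $\tau$ staying within distance $R$ of $\tau_1$. It passes through a chain of our unit discs, whose centers have $\tau$ within $R+1$ of $\tau_1$. Let $\Gamma_F^0$ consist of the elements of $\Gamma_F$ whose monodromy has trivial $\SL_2$-block. Modulo $\Gamma_F^0$ there are only $e^{O(R)}$ such centers, by Proposition \ref{est}(b). So, after replacing $y$ by a $\Gamma_F^0$-translate, we can shorten the chain to length $e^{O(R)}$.

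Now multiply the matrices of Proposition \ref{est}(a) along the chain, using
$$
(\mathsf A_1,u_1)(\mathsf A_2,u_2)=(\mathsf A_1\mathsf A_2,\ u_1\mathsf A_2+u_2).
$$
The $\SL_2$-block of each partial product is $\ll e^R$. Hence the last center $x$ satisfies
\begin{equation}\label{access}
\dist(\tau(x),\tau_1)\leq R+1,\qquad|\Phi_1^{-1}\Phi(x)|\leq e^{O(R)} .
\end{equation}
Translation by $\Gamma_F^0$ changes neither $\tau(y)$ nor $H_y(F)$. In particular, $H_y(F)\leq e^{a'L+O(R)}<e^{A'L}$ if $A'$ is large.

So, to reach height $e^{A'L}$, the path must first bring $\tau$ to the circle of radius $R$ around $\tau_1$, at distance at most $1$ from $\tau(x)$ for a center $x$ satisfying \eqref{access}. By conformal invariance of Brownian motion, each value of $\tau(x)$ accounts for a probability $\ll e^{-R}$. We will show that each orbit of centers gives at most $e^{R/2+O(L)}$ such values. The total probability is then at most $e^{-R/2+O(L)}\leq e^{-cL}$.

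It is enough to show that the values coming from one orbit of centers lie in one orbit of a subgroup of $\SL_2(\Z)$ that is not Zariski dense. Indeed, modulo $\pm1$ such a subgroup has a trivial or infinite cyclic subgroup of index at most $3$. A hyperbolic cyclic group has $\ll R$ points of an orbit in a disc of radius $R+1$. A parabolic one is conjugate in $\SL_2(\Z)$ to a group of integer translations. After this conjugation $\tau(x)$ and $\tau_1$ have imaginary parts at most $e^{O(L)}$, so there are at most $e^{R/2+O(L)}$ points.

Let $G_F$ be the algebraic stabilizer of $F$ in $G$. If $G_F$ does not map onto $\SL_2$, we are done. Suppose that it does. The kernel is an $\SL_2$-stable subspace of $\mathrm{Mat}_{n\times2}$, so it equals $\{u:\pi u=0\}$ for an orthogonal projector $\pi$ of $\R^n$. Every cocycle of $\SL_2$ with values in $\pi\,\mathrm{Mat}_{n\times2}$ is a coboundary, because the central element $-1$ acts as $-1$. Hence
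$$
G_F=\{(\mathsf A,u):\pi u=b(\mathsf A-1)\}
$$
for a unique $b$ with $\pi b=b$.

For $\Phi=(\mathsf A,u)\in G(\R)$, the group $\Phi^{-1}G_F\Phi$ has the same description with $b_\Phi=b\mathsf A-\pi u$ in place of $b$. Moreover $\Phi\in G_F(\R)\cdot(1,b-b_\Phi)$. The group $G_F$ has no non-trivial character, so it acts on $F$ with determinant $1$. It follows that
\begin{equation}\label{offset}
H_{y_1}(F)\ll\big(1+|b_{\Phi_1}|+|b_{\Phi(y_0)}|\big)^{O(1)}H_{y_0}(F).
\end{equation}
In reduced coordinates at $y_0$, the Lie algebra of $G_F$ is cut out by linear equations with integer coefficients of size $e^{O(aL)}$. By Cramer's rule, it has an element of that size with upper block $\mathrm{diag}(1,-1)$. This gives $|b_{\Phi(y_0)}|\leq e^{O(aL)}$.

Let $x$ and $\sigma x$ both satisfy \eqref{access}, with $\sigma\in\Gamma_F$. Then $\Phi_1^{-1}M_\sigma\Phi_1=(\mathsf A,u)$ has size $e^{O(R)}$, and $\pi u=b_{\Phi_1}(\mathsf A-1)$. The trace of $\mathsf A$ is an integer. If it is not $2$, then $|\det(\mathsf A-1)|\geq1$, so $|b_{\Phi_1}|\leq e^{O(R)}$. By \eqref{offset}, this contradicts the choice of $a'$.

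Fix $x$. We have shown that the $\SL_2$-blocks of all these $M_\sigma$, and their pairwise quotients, have trace $2$. If two non-trivial unipotent matrices have different fixed lines, then their quotient does not have trace $2$. So all the blocks lie in one unipotent subgroup, as required.
\end{proof}

We prove Proposition \ref{key} by descending induction on $j=r,\dots,1$, in the following form.
\begin{quote}
$(*_j)$ For every $A\geq1$ there is a scale with $\nu(\Sigma_{4j})\ll_A(g+m)L^{r-j}$ such that $\mu_{F,x}(D(x))\ll_AL$ whenever $x\in X_{4j}$, $\dim F\geq j$ and $H_x(F)\leq e^{AL}$.
\end{quote}
Near $x$ we have $v_{V,x}=\kappa\log|\omega_x|+O(L)$. So $(*_r)$ holds with $\varrho=1/100$. From now on we assume $(*_{j+1})$, fix $A$, and put $X=X_{4j+3}$.

We often use Harnack's inequality in this form. If $f\geq0$ is superharmonic on $20D(x)$, then its mean on $10D(x)$ and the mass of $-f$ there are $\ll\inf_{D(x)}f$. If $f$ is harmonic, then so is its supremum on $10D(x)$.

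For any scale, let $v^*_{F,x}$ be the least harmonic majorant of $v_{F,x}$ on $20D(x)$. By Proposition \ref{est}(c) and Harnack's inequality,
\begin{equation}\label{apriori}
\text{the mean of $v^*_{V,x}-v_{F,x}$ and the supremum of $v^*_{V,x}-v^*_{F,x}$ on $10D(x)$ are $\ll\cD(x)$.}
\end{equation}
There is an absolute constant $c_0\in(0,1)$ such that Brownian motion from any point of $20D(x)$ hits any given $D(x')$ that meets $20D(x)$, before leaving $30D(x)$, with probability at least $c_0$. Fix $Q=e^{cL}$, with $c\geq1$, so large that $c_0Q$ exceeds the supremum in \eqref{apriori}. This choice does not depend on the scale.

\subsection*{Choice of constants}
We choose $a_j<A_j<a_{j+1}<\dots<A_{r-1}<a_r$ in this order.
\begin{itemize}
\item $a_j$ is such that height at most $e^{AL}$ at a point implies height at most $e^{a_jL}$ within distance $1$.
\item $A_i/2$ exceeds, by a large constant, the number $A'$ that Lemma \ref{walk} gives for $c$ and $a=a_i+O(1)$. The margins allow for \eqref{move}.
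\item $a_{i+1}$ is such that, if two subspaces have height at most $e^{A_iL}$ at two points at distance at most $1$, then their sum has height at most $e^{a_{i+1}L}$ at both points.
\end{itemize}

Let $\varrho$ be a scale given by $(*_{j+1})$ for a constant sufficiently larger than $a_r$. Implied constants may now depend on $A$. Suppose that $x\in X$, $\dim F>j$ and $H_x(F)\leq e^{a_rL}$. Covering $20D(x)$ by boundedly many discs $\frac12D(x')$ and using \eqref{move}, we get $\mu_{F,x}(20D(x))\ll L$. By the Riesz decomposition,
\begin{equation}\label{tame}
v^*_{F,x}-v_{F,x}\geq0\quad\text{has mean $\ll L$ on $20D(x)$.}
\end{equation}
If $x'$ is another such point, then \eqref{move}, \eqref{tame} and the mean value property give
\begin{equation}\label{compare}
v^*_{F,x'}=v^*_{F,x}+O(L)\quad\text{on }10D(x)\cap10D(x').
\end{equation}

\subsection*{The regions where a subspace is small}
For each $F$ of dimension $i\geq j$, we define sets $U'_F\subseteq U_F\subseteq X$ and a function $p_F$, by descending induction on $i$. For $F=V$, put $U'_V=U_V=X$ and $p_V=0$.

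For $i<r$ and $x\in X$, define on $20D(x)$ the function
$$
w_{F,x}=\min\big\{v^*_{F',x}+Qp_{F'}\ :\ F'\supsetneq F,\ x\in U'_{F'}\big\}.
$$
For a large constant $B_i$, put
$$
U_F=\Big\{x\in X:H_x(F)\leq e^{A_iL},\ \inf_{D(x)}(w_{F,x}-v_{F,x})>B_iL\Big\}.
$$
Let $\Omega_F$ be the union of the discs $30D(x)$ with $x\in U_F$. Let $T_F$ be the union of the discs $D(x)$ with $x\in U_F$ and $H_x(F)\geq e^{A_iL/2}$. Let $p_F(y)$ be the probability that Brownian motion from $y$ hits $T_F$ before leaving $\Omega_F$. Finally, let $U'_F$ be the set of $x\in U_F$ such that $20D(x)$ does not meet $T_F$.

The construction is $\Gamma$-equivariant. If $x\in U'_F$, then $H_x(F)<e^{A_iL/2}$ and $p_F$ is harmonic on $20D(x)$. If $x\in U_F\setminus U'_F$, then $p_F\geq c_0$ on $20D(x)$. Thus $w_{F,x}$ is a minimum of finitely many harmonic majorants of $v_{F,x}$. It is superharmonic, and $v_{F,x}\leq w_{F,x}\leq v^*_{V,x}$.

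Suppose that $x\in X\setminus U_F$ and $H_x(F)\leq e^{A_iL}$. Then one of these harmonic majorants comes within $B_iL+1$ of $v_{F,x}$ somewhere in $D(x)$. By Harnack's inequality, on $10D(x)$,
\begin{equation}\label{shallow}
w_{F,x}\leq v^*_{F,x}+O(B_iL),\qquad w_{F,x}-v_{F,x}\text{ has mean }\ll B_iL,\qquad v_{F,x}\text{ has mass }\ll B_iL .
\end{equation}

\begin{lemma}\label{disjoint}
The constants $B_{r-1},\dots,B_j$ can be chosen so that the following hold for $j\leq i<r$.
\begin{enumerate}[(a)]
\item If $F\neq F'$ have dimension $i$, $x\in U_F$ and $x'\in U_{F'}$, then $\dist(x,x')>\varrho(x)/10$.
\item If $\dim F=i$, $x\in U_F$ and $H_x(F)\leq e^{a_iL}$, then $p_F\leq1/Q$ on $20D(x)$. In particular, $x\in U'_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume both statements in dimensions larger than $i$, and suppose that (a) fails. The space $F''=F+F'$ has height at most $e^{a_{i+1}L}$ at $x$ and at $x'$. We claim that
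$$
w_{F,x}\leq v^*_{F'',x}+O(L)\quad\text{on }D(x).
$$
This is clear if $F''=V$. Otherwise, it follows from (b) if $x\in U_{F''}$, and from $w_{F,x}\leq w_{F'',x}$ and \eqref{shallow} if $x\notin U_{F''}$. The same bound holds for $F'$ at $x'$.

By the facts on heights in Section \ref{sec:count}, $v_{F'',x}\leq\max(v_{F,x},v_{F',x'})+O(L)$. With the definitions of $U_F$ and $U_{F'}$ and with \eqref{compare}, we obtain
$$
v_{F'',x}\leq v^*_{F'',x}+O(L)-B_iL\quad\text{on }\tfrac12D(x).
$$
The implied constant does not depend on $B_i$. For large $B_i$ this contradicts \eqref{tame}, which proves (a).

Since $\sigma U_F=U_{\sigma F}$, part (a) shows that $U_F$ satisfies the hypothesis of Lemma \ref{walk}. That lemma and the choice of $A_i$ give (b).
\end{proof}

The $B_i$ are now fixed, and implied constants may depend on them.

\begin{lemma}\label{cont}
If $\dim F=j$ and $x,x'\in X$, then $w_{F,x'}=w_{F,x}+O(L)$ on $10D(x)\cap10D(x')$.
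\end{lemma}

\begin{proof}
Let $F'\supsetneq F$ with $x\in U'_{F'}$. By symmetry, it suffices to show that
$$
w_{F,x'}\leq v^*_{F',x}+Qp_{F'}+O(L)
$$
on the intersection. If $x'\in U'_{F'}$, which includes the case $F'=V$, this follows from \eqref{compare}. If $x'\in U_{F'}\setminus U'_{F'}$, then $p_{F'}\geq c_0$. So $v^*_{F',x}+Qp_{F'}\geq v^*_{V,x}$ by the choice of $Q$, and we are back to the case $F'=V$.

Finally, suppose that $x'\notin U_{F'}$. Put $i=\dim F'$. Since $H_x(F')<e^{A_iL/2}$, we have $H_{x'}(F')\leq e^{A_iL}$. By \eqref{shallow}, $w_{F,x'}\leq w_{F',x'}\leq v^*_{F',x'}+O(L)$, and we conclude with \eqref{compare}.
\end{proof}

\subsection*{The total mass}
For $x\in X_{4j+1/2}$ there is at most one $F$ of dimension $j$ with $x\in U_F$ and $H_x(F)\leq e^{a_jL}$. Put $\mathfrak m(x)=\mu_{F,x}(D(x))$ if there is one, and $\mathfrak m(x)=0$ otherwise.

\begin{lemma}\label{green}
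We have $\int_{\Sigma_{4j+1/2}}\mathfrak m\,d\nu\ll(g+m)L^{r-j}$.
\end{lemma}

\begin{proof}
By normalizing radial bump functions, we obtain an equivariant family of smooth functions $\phi_x\geq0$ with $\int_\D\phi_x(y)\,d\nu(x)=1$ for all $y$. We can arrange that $\phi_x$ is supported in $2D(x)$, is $\gg1$ on $D(x)$, and has derivatives of order $l\leq2$ of size $\ll\varrho(x)^{-l}$.

Let $\xi\geq0$ be a smooth function on $\Sigma$ with bounded derivatives, equal to $0$ on $\Sigma_{4j+1}$ and to $1$ outside $\Sigma_{4j+2}$. Let $\Psi$ be a smooth, convex, non-increasing function with $\Psi(0)=1$ that vanishes on $[c_0,\infty)$.

Fix $F$ of dimension $j$ and put
$$
\psi=\Psi(p_F+\xi),\qquad\chi=\int_{U_F}\phi_x\,d\nu(x),\qquad f(y)=w_{F,y}(y)-v_{F,y}(y)\geq0 .
$$
These functions are $\Gamma_F$-invariant. We call $x\in U_F$ \emph{relevant} if $\psi$ is not identically zero on $2D(x)$. A relevant point lies in $U'_F\cap X_{4j+5/2}$. So on $2D(x)$ the function $\psi$ is smooth, with derivatives of order $l\leq2$ of size $\ll\varrho(x)^{-l}$. By convexity, $\Delta\psi\geq0$ there, except on $J=X_{4j+2}\setminus X_{4j+1}$, where $\Delta\psi\geq-O(1)$.

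By Lemma \ref{cont} and \eqref{move}, $f=w_{F,x}-v_{F,x}+O(L)$ on $2D(x)$. Since $w_{F,x}$ is superharmonic,
$$
\int\psi\phi_x\,d\mu_{F,x}\leq-\int f\,\Delta(\psi\phi_x)\,d\mathcal A+O(L).
$$
By Lemma \ref{disjoint}(a), the quotient $\overline U=\Gamma_F\backslash U_F$ embeds in $\Sigma_{4j+3}$. Integrating over $\overline U$ and unfolding gives
\begin{equation}\label{flux}
\int_{\overline U}\Big(\int\psi\phi_x\,d\mu_{F,x}\Big)d\nu(x)\leq-\int_{\Gamma_F\backslash\D}f\,\Delta(\psi\chi)\,d\mathcal A+O\big(L\nu(\overline U)\big).
\end{equation}

We split the integral on the right into two parts. Consider first the points $y$ such that the disc of radius $3\varrho(y)$ around $y$ lies in $U_F$. Near such a point $\chi=1$, so $-f\Delta(\psi\chi)\leq O(f\chi1_J)$. By \eqref{apriori}, the mean of $f$ on $2D(x)$ is $\ll\cD(x)$. After unfolding again, these points contribute at most
$$
O\Big(\int_{\overline U\setminus\Sigma_0}\cD\,d\mathcal A\Big).
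$$

At the remaining points $y$, we bound $|\Delta(\psi\chi)|$ by $\int_{U_F}|\Delta(\psi\phi_x)|\,d\nu(x)$. Let $x$ be relevant and suppose that $2D(x)$ contains such a point. Then some $x'\notin U_F$ lies within $6\varrho(x)$ of $x$. We have $x'\in X$, $H_{x'}(F)\leq e^{A_jL}$ and $2D(x)\subseteq10D(x')$. By \eqref{shallow} and Lemma \ref{cont}, the mean of $f$ on $2D(x)$ is $\ll L$. So these points contribute $\ll L\nu(\overline U)$.

If $x\in U_F$ and $\mathfrak m(x)\neq0$, then $\psi\geq1/2$ on $D(x)$, by Lemma \ref{disjoint}(b). So the left side of \eqref{flux} is $\gg\int_{\overline U\cap\Sigma_{4j+1/2}}\mathfrak m\,d\nu$. Now sum over representatives $F$ of the $\Gamma$-orbits. The sets $\overline U$ are disjoint in $\Sigma$, so the integral in the lemma is
$$
\ll L\,\nu(\Sigma_{4j+3})+\int_{\Sigma_{4r}\setminus\Sigma_0}\cD\,d\mathcal A .
$$
We conclude by $(*_{j+1})$ and Proposition \ref{est}(c).
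\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
It remains to deduce $(*_j)$. Let $C$ be a large constant. For $x'\in X_{4j}$, let $\varrho_1(x')$ be the largest $s\leq\varrho(x')$ such that the open disc of radius $s$ around $x'$ has $\mu_{F,x'}$-measure at most $CL$ for all $F$ with $\dim F=j$ and $H_{x'}(F)\leq e^{AL}$. By Proposition \ref{est}(d), $\varrho_1\geq\varrho_*$. Put
$$
\varrho'(x)=\min\Big\{\varrho(x),\ \inf_{x'\in X_{4j}}\big(\varrho_1(x')+\dist(x,x')/100\big)\Big\}.
$$
This is a scale, and it satisfies the mass bound of $(*_j)$. We must estimate the associated measure $\nu'$.

Fix $x_0\in X_{4j+1/2}$ and $s\leq10^{-4}\varrho(x_0)$. Suppose that $x\in\frac14D(x_0)$ has $s\leq\varrho'(x)<2s$. Then there is $x'$ within $200s$ of $x$ with $\varrho_1(x')<2s$. So, for some $F$ as above, the disc of radius $2s$ around $x'$ has $\mu_{F,x'}$-measure greater than $CL$. By \eqref{move}, $H_{x_0}(F)\leq e^{a_jL}$, and the disc of radius $204s$ around $x$ has $\mu_{F,x_0}$-measure at least $CL/2$.

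This disc lies in $D(x_0)$. For large $C$, \eqref{shallow} forces $x_0\in U_F$. Thus $F$ is the subspace that defines $\mathfrak m(x_0)$, and it does not depend on $x$. By Fubini's theorem, the set of these $x$ has area $\ll s^2\mathfrak m(x_0)/L$.

There are $O(L)$ dyadic values of $s$ to consider. Hence
$$
\nu'\big(\tfrac14D(x_0)\big)\ll1+\mathfrak m(x_0).
$$
Integrating with respect to $\nu$ and using Lemma \ref{green} gives $\nu'(\Sigma_{4j})\ll(g+m)L^{r-j}$. This proves $(*_j)$, and the proposition follows from $(*_1)$.
\end{proof}

\section{Bounded height and small relations}\label{sec:height}

Implied constants in this section depend only on $n$. We first need a form of Silverman's specialization theorem \cite{Sil83} with polynomial dependence on the curve.

\begin{lemma}\label{height}
If $P_1(\bo c),\dots,P_n(\bo c)$ are linearly dependent over $\Z$, then $\bo c$ is algebraic and $h(\lambda(\bo c))\leq(2K)^\gamma$.
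\end{lemma}

\begin{proof}
A non-trivial relation cuts out a finite set defined over $k$, so $\bo c$ is algebraic. Put $h_0=h(\lambda(\bo c))$ and assume $h_0\geq1$.

We normalize canonical heights by means of the abscissa, and write $\hat\delta$ for the canonical height over $\Qbar(\mathcal B)$. By \cite{Zimmer}, every section $P$ satisfies
$$
\hat\delta(P)=\deg x(P)+O(m),\qquad\hat h(P(\bo c))=h(x(P(\bo c)))+O(h_0).
$$
By \cite{Sil24}, a non-torsion point of $E_\lambda$ of degree at most $m$ over $\Qbar(\lambda)$ has canonical height $\gg m^{-2}$ relative to that field. That is, $\hat\delta(P)\gg1/m$. By Minkowski's theorem, the Gram matrix of $P_1,\dots,P_n$ for $\hat\delta$ has determinant $\gg m^{-n}$. Its entries are $\ll d$, so its least eigenvalue is at least $(2K)^{-\gamma}$.

We use the following weak form of a theorem of Habegger \cite{Hab}. If $f\in\Qbar[X,Y]$ is irreducible, of degrees $p,q\geq1$ in $X,Y$, and $f(x,y)=0$, then
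$$
\left|\frac{h(x)}q-\frac{h(y)}p\right|\ll(p+q+h(f))\,\big(1+h(x)+h(y)\big)^{1/2}.
$$
Let $P$ be one of the $P_i$ or $P_i+P_j$, and let $N$ be an integer so large that $x(NP)$ is non-constant. By elimination, the irreducible polynomial relating $x(NP)$ and $\lambda$ has degree and height at most $(2NK)^\gamma$. If $x(NP)$ has a pole at $\bo c$, this already gives $h_0\leq(2NK)^\gamma$. Otherwise, the estimates above yield
$$
\Big|\hat h(P(\bo c))-\frac{h_0}m\hat\delta(P)\Big|\ll\frac{h_0}{N^2}+(2NK)^\gamma h_0^{1/2}.
$$
Take $N$ to be a sufficiently large fixed power of $2K$, rounded up. If $h_0$ exceeds a further fixed power of $2K$, then the Gram matrix of the $P_j(\bo c)$ is positive definite. This contradicts their dependence.
\end{proof}

\begin{lemma}\label{relations}
Let $\bo c$ be exceptional, of degree at most $N$ over $k$. There is $T\leq(2NK)^\gamma$ such that $\lambda(\bo c)$ has degree and height at most $T$ and the following holds. In case \textup{(i)}, there are two independent relations with coefficients at most $T$. In case \textup{(ii)}, the endomorphism ring is $\Z[\varphi]$ with $|\varphi|\leq T$, and there is a non-trivial relation over it with coefficients of modulus at most $T$.
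\end{lemma}

\begin{proof}
We use \cite[Lemma 6.1]{BC}, which rests on work of Masser and David. It states the following. Let $l$ dependent points of $E_{\lambda_0}$ have canonical height at most $q\geq1$, and let them and $\lambda_0$ be defined over a number field of degree $D$. Then their lattice of relations has generators of norm
$$
\ll_l D^{O_l(1)}(1+h(\lambda_0))^{2l}q^{(l-1)/2}.
$$
Since $x_j(\bo c)$ is a root of $f_j(X,\lambda(\bo c))$, we have $\hat h(P_j(\bo c))\leq(2K)^\gamma(1+h(\lambda(\bo c)))$. In case (i), we conclude by Lemma \ref{height}.

In case (ii), let $-\delta$ be the discriminant of the endomorphism ring. Its class number is at most $N[k:\Q]$, so $\delta\ll(NK)^3$ by Siegel's theorem. The $j$-invariant is an algebraic integer whose conjugates are at most $\exp(O(\sqrt\delta))$. Hence $h(\lambda(\bo c))\ll\sqrt\delta$. We can take $|\varphi|^2\leq\delta$, and $\varphi$ is defined over an extension of $k(\bo c)$ of degree at most $2$. Now apply the quoted lemma to the $2n$ points $P_j(\bo c)$ and $\varphi P_j(\bo c)$.
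\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We may assume $\epsilon\leq1/4$. Exceptional points are algebraic, and their conjugates over $k$ are exceptional. So it suffices to bound the cardinality $N$ of a non-empty finite set $S$ of exceptional points that is stable under $\mathrm{Gal}(\Qbar/k)$. Each point of $S$ has degree at most $N$ over $k$.

Put $L=\log(2NK)+L_0$, where $L_0$ is large in terms of $n$ and $\epsilon$. For $\gamma_0$ we take the exponent in Lemma \ref{relations}. Lift each point of $S$ to $\mathcal B$. Whatever the value of $\kappa$, at most $|\Pi|\ll g+m$ of the lifts lie in $\Pi$. The others are small, and so lie in $\Sigma_0$. Let $\widetilde S\subseteq\D$ be their preimage.

Let $x\in X_1$ and use reduced coordinates at $x$. Let $y\in\widetilde S$ lie within distance $1$ of $x$. By Proposition \ref{est}(a) and (b), the entries of $\Phi(y)^{\pm1}$ are at most $e^{\gamma L}$. Each relation $\sum a_jP_j(\bo c)=O$ from Lemma \ref{relations} therefore gives
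$$
a_1z_1(y)+\dots+a_nz_n(y)=b_1\omega_1(y)+b_2\omega_2(y),
$$
with integers $b_1,b_2$ of modulus at most $e^{\gamma L}$. In case (ii) we also have $\varphi\omega_1(y)=b_1'\omega_1(y)+b_2'\omega_2(y)$, with integers of the same size and $b_2'\neq0$.

In both cases, $Z(y)$ is annihilated by two independent vectors as in Proposition \ref{local}, with an exponent $a$ that depends only on $n$. In particular, $a$ does not depend on $\kappa$. We may therefore let $\kappa$ and $A$ be given by Proposition \ref{local} for this $a$ and for $\epsilon$. From now on, implied constants depend only on $n$ and $\epsilon$.

Take the scale given by Proposition \ref{key} for a constant sufficiently larger than $A$. In reduced coordinates, $\|\cdot\|_x$ and $\|\cdot\|$ agree up to a factor $e^{O(L)}$. So the restriction of $Z$ to $D(x)$, identified with the unit disc, satisfies the hypotheses of Proposition \ref{local}. Hence
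$$
\big|\widetilde S\cap\tfrac15D(x)\big|\ll e^{\epsilon L}\qquad\text{for all }x\in X_1 .
$$

For each $y\in\widetilde S$, the set of $x$ with $y\in\frac15D(x)$ lies in $X_1$ and has $\nu$-measure $\gg1$. Integrating the last bound over $\Sigma_1$ therefore gives
$$
N\ll|\Pi|+e^{\epsilon L}\nu(\Sigma_1)\ll(g+m)L^re^{\epsilon L}\ll(g+m)(NK)^{2\epsilon}.
$$
Since $2\epsilon\leq1/2$ and $g+m\leq K^2$, this first shows that $N\ll K^5$. Substituting back, we get $N\ll(g+m)K^{12\epsilon}$. Replacing $\epsilon$ by $\epsilon/12$ proves Theorem \ref{main}. \qed

\end{document}
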